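# Global nonlinear stability of expanding affine motions of an incompressible fluid surrounded by vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the affine solutions of the free-boundary incompressible Euler equations which flatten to a sheet are globally nonlinearly stable, in every dimension $n\ge2$. In the plane these are all the affine motions that are unbounded in the future. The perturbations are small in a Gevrey space of index $n/(n-1)$. They need not be symmetric or irrotational, and no Taylor sign condition is imposed. The perturbed drop stays smooth and embedded for all time, its particles scatter, and it collapses onto an expanding hypersurface. For generic such motions we prove that the Gevrey index in the stability estimate is sharp.

## 1. Introduction

Let $B$ be the unit ball of $\mathbb R^n$, $n\ge2$, and let $\rho=1-|y|^2$. A drop of ideal incompressible fluid in vacuum, without gravity or surface tension, is described by a flow map $X(t,\cdot):\bar B\to\mathbb R^n$ and a pressure $p$ satisfying
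$$X_{tt}+\operatorname{cof}(\nabla X)\nabla p=0,\quad \det\nabla X=1\ \text{ in }B,\qquad p=0\ \text{ on }\partial B.\tag{1}$$
Data $(X,X_t)|_{t=0}=(X_0,X_1)$ are *compatible* if $\det\nabla X_0=1$ and $\operatorname{cof}(\nabla X_0):\nabla X_1=0$. The *affine motions* are the solutions
$$X=A(t)y,\qquad p_A=\tfrac12\lambda(t)\rho,\qquad \ddot A=\lambda\operatorname{cof}A,\qquad \det A=1 .$$
They are the geodesics of $\mathrm{SL}(n,\mathbb R)$ for the Euclidean metric, and they exist for all time.

### Previous results

Affine motions go back to Dirichlet. Sideris [S] studied their asymptotics for $n=3$, Roberts, Shkoller and Sideris [RSS] classified them for $n=2$, and Rosevear, Sottile and Wong [RSW] treated general $n$. For a *compressible* gas, global stability under non-affine perturbations was proved by Hadžić and Jang [HJ] and by Shkoller and Sideris [SS]. Those proofs use expansion in all directions, which incompressibility forbids. For a liquid, the results on non-affine perturbations known to me are linear, such as those of Pukhnachev [P] and Andreev [A].

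Problem (1) is locally well posed in Sobolev spaces under the Taylor sign condition [L, CS], and can be ill posed without it [E]. Global existence is known for small irrotational waves on an unbounded ocean [W, GMS, IP, AD], and recently with two point vortices [V]. For three-dimensional gravity waves with vorticity of size $\varepsilon$ vanishing on the surface, Ginsberg and Pusateri [GP] reach times of order almost $\varepsilon^{-1}$. I know of no earlier global existence theorem for an open set of data for a bounded drop, even a planar irrotational one. Nor do I know of one for the free-boundary incompressible Euler equations that allows general perturbations of the vorticity.

### New results

Call an affine motion a **pancake** if $\liminf_{t\to\infty}t^{1-n}|\operatorname{cof}A(t)|>0$. This means that $n-1$ semi-axes of the ellipsoid grow linearly. By Lemma 3 below, pancakes form a nonempty open set of affine motions, and $A_\infty=\lim_{t\to\infty}\dot A$ exists and has rank $n-1$. For $n=2$, every motion unbounded as $t\to\infty$ is a pancake; the others are rigid or tend to a rigid rotation [RSS, §12].

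The matrix $\varpi=A^\top\dot A-\dot A^\top A$ is constant. It is the Lagrangian vorticity. A pancake is **sheared** if $\varpi$ does not annihilate $\ker A_\infty$. This holds for generic pancakes, and for $n=2$ it just means that the vorticity is nonzero.

Let $\mathcal P_k$ be the polynomials of degree at most $k$, and let $V_k=\mathcal P_k\ominus\mathcal P_{k-1}$ in $L^2(B)$. Write $f_k=P_kf$ for the orthogonal projection onto $V_k$, and $\|\cdot\|$ for the $L^2(B)$ norm. Let $\Lambda$ act on $V_k$ as multiplication by $\langle k\rangle=1+k$. Put
$$\gamma=1-\tfrac1n,\qquad \|f\|_r=\|e^{r\Lambda^\gamma}f\|,\qquad \mathcal G_r=\{f:\|f\|_r<\infty\}\quad(r>0).$$
Every $\mathcal G_r$ contains all functions of classical Gevrey index less than $n/(n-1)$ on $\bar B$, as one sees by applying powers of the Legendre operator of §3. In particular it contains all analytic functions, and also bump functions.

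**Theorem 1 (global stability).** *Let $n\ge2$, let $A$ be a pancake, and let $r>0$. There are $R,\varepsilon_0,C>0$ such that, for all compatible data with*
$$\varepsilon:=\|X_0-A(0)y\|_R+\|X_1-\dot A(0)y\|_R\le\varepsilon_0,$$
*problem (1) has a solution $X\in C^2([0,\infty);\mathcal G_r)$. It is unique in $C^2([0,t_1];\mathcal G_{r'})$ for all $t_1,r'>0$. Moreover:*

*(a) $X(t,\cdot)$ is an embedding of $\bar B$ for every $t\geq0$.*

*(b) There are $V,W$ with $\|V\|_r+\|W\|_r\le C\varepsilon$ and*
$$\|\partial_t^j(X-A(t)y-tV-W)\|_r\le C\varepsilon(1+t)^{-1-j},\qquad j=0,1,2.$$

*(c) $\|p-p_A\|_{C^j(\bar B)}\le C_j\varepsilon(1+t)^{-n-2}$ for every $j$.*

*(d) The drop $X(t,\bar B)$ is within Hausdorff distance $C(1+t)^{1-n}$ of $(1+t)\Sigma(t)$, where $\Sigma(t)$ is a smooth embedded $(n-1)$-disc. As $t\to\infty$, $\Sigma(t)$ converges smoothly to a disc that is $O(\varepsilon)$-close to $A_\infty\bar B$.*

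For example, one may take $X_0=\Theta\circ A(0)$ and $X_1=u_0\circ X_0$. Here $\Theta$ is any volume-preserving map analytically close to the identity, and $u_0$ is any divergence-free field analytically close to the affine velocity.

For $n=3$ and sheared $A$, part (b) and Cauchy's formula $\omega(t,X)=\nabla X(\nabla X_0)^{-1}\omega(0,X_0)$ show that $|\omega|$ is comparable to $t$ throughout the fluid for large $t$. So we obtain an open set of global smooth finite-energy Euler flows with unbounded vortex stretching.

**Theorem 2 (sharpness).** *Let $n\ge2$ and let $A$ be a sheared pancake. There is $c>0$ such that, for all large $k$, the linearization of (1) at $A$ has a nonzero solution $\zeta(t)\in V_k^n$ with*
$$\sup_{t\ge0}\|\zeta_t(t)\|\ge e^{2ck^\gamma}\big(\|\zeta(0)\|+\|\zeta_t(0)\|\big).$$
*Among the solutions of Theorem 1, however small $\varepsilon_0$ is, the ratio*
$$\frac{\sup_{t\ge0}\|X_t-\dot Ay\|}{\|X_0-A(0)y\|_c+\|X_1-\dot A(0)y\|_c}$$
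*is unbounded.*

Thus the Lipschitz estimate of Theorem 1 holds with the weight $e^{Rk^{1-1/n}}$ for large $R$ and fails for small $R$. It therefore fails for every smaller exponent and in every Sobolev space. Theorem 2 does not assert that rougher solutions break down. I do not treat Sobolev perturbations of irrotational flows, or ellipsoids that collapse along two or more axes.

### Method

A projective change of time, familiar in gas dynamics [Se], turns (1) into a problem on $0<s\le1$ in which the thickness $\delta=s^n$ of the drop tends to zero. The pressure equation then degenerates, most severely at the rim. Three facts overcome this.

1. The pressure problem on every ellipsoid is diagonal in the spaces $V_k$. The analogous fact for the Leray projector is known in the theory of rotating fluids [BR, CV].
2. An identity for rotation fields (Lemma 4) shows that the degeneration costs only a factor $\min(k,\delta^{-1})$, up to and including the rim. The time integral of this factor is $O(k^{1-1/n})$.
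3. The particles can be continuously relabelled so that the collapsing direction stays vertical. The relabelling is switched off at degrees $k\gg\delta^{-1}$, where it would lose derivatives.

The estimates are closed by a Gevrey energy method with a time-dependent weight, in the spirit of [LO, BM].

**Notation.** We write $y=(y',y_n)$, and $f=(f',f^n)$ for vectors. We set
$$\Omega_{ij}=y_i\partial_j-y_j\partial_i,\qquad \{f_1,\dots,f_n\}=\det(\partial_jf_i),$$
$$\nabla_\delta=(\delta\nabla',\partial_n),\qquad \nabla^\delta=(\nabla',\delta^{-1}\partial_n).$$
The second derivative of the determinant is $\det''$. Polynomial spaces and norms apply to vectors componentwise.

## 2. Compactifying time

Put $s=(1+t)^{-1}$, $\delta=s^n$, $Y=sX$ and $p=s^{n+2}q$. Then $X_t=Y-sY_s$ and $X_{tt}=s^3Y_{ss}$. So (1) becomes
$$Y_{ss}+\operatorname{cof}(\nabla Y)\nabla q=0,\qquad \det\nabla Y=\delta,\qquad q|_{\partial B}=0,\tag{2}$$
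to be solved from $s=1$ down to $s=0$, with $Y(1)=X_0$ and $Y_s(1)=X_0-X_1$. The matrix $\hat A=sA$ solves
$$\hat A_{ss}=\hat\lambda\operatorname{cof}\hat A,\qquad \hat\lambda=\frac{\delta_{ss}-\det''(\hat A)[\hat A_s,\hat A_s]}{|\operatorname{cof}\hat A|^2}.\tag{3}$$

**Lemma 3.** *For a pancake, $\hat A$ extends smoothly to $[0,1]$, and $\hat A(0)=\lim_{t\to\infty}\dot A$ has rank $n-1$. Pancakes form a nonempty open set, in which the sheared ones are open and dense.*

*Proof.* Since $|\dot A|$ is constant, $\hat A$ is bounded. By hypothesis $|\operatorname{cof}\hat A|$ is bounded below. Hence
$$\tfrac12\partial_s|\hat A_s|^2=\hat\lambda\delta_s=O(1+|\hat A_s|^2),$$
so $\hat A_s$ is bounded. The solution stays in a compact subset of the domain of the smooth equation (3), and so extends to $s=0$. There $\det\hat A=0$ and $\operatorname{cof}\hat A\ne0$. Also $\dot A=\hat A-s\hat A_s\to\hat A(0)$. Openness follows from continuous dependence.

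Conversely, prescribe $\hat A(0)$ of rank $n-1$ and $\hat A_s(0)\perp\operatorname{cof}\hat A(0)$. Then (3) gives $\det\hat A=\delta$, and so defines a pancake. If $e$ spans $\ker\hat A(0)$, then
$$\varpi e=-\hat A(0)^\top\hat A_s(0)e,\tag{4}$$
which is nonzero for an open dense set of these data. ∎

Rotate space so that the last row of $\hat A(0)$ vanishes. The first $n-1$ rows of $\hat A(s)$ are independent for every $s\in[0,1]$. Let $e(s)$ be a smooth unit vector orthogonal to them, and rotate the labels so that $e(1)=e_n$. Solve
$$O_s=(e_s\otimes e-e\otimes e_s)O,\qquad O(1)=I.$$
Then $O\in\mathrm{SO}(n)$ and $Oe_n=e$. Define
$$T=\hat AO,\qquad T_1=\hat A_sO,\qquad T_2=\hat A_{ss}O,\qquad w^0=-O^\top O_s\,y.$$
The upper left $(n-1)\times(n-1)$ block $T'$ of $T$ is invertible on $[0,1]$, and the last column of $T$ is $(\delta/\det T')e_n$. Thus $F=T\operatorname{diag}(1,\dots,1,\delta^{-1})$ is a smooth curve in $\mathrm{SL}(n)$ on $[0,1]$, and
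$$\nabla^\delta(Ty)=F,\qquad \operatorname{cof}(T)\nabla=F^{-\top}\nabla_\delta.\tag{5}$$

## 3. Polynomials on the ball

We use the classical Markov–Nikolskii inequalities
$$\|f\|_{C^j(\bar B)}\lesssim\langle k\rangle^{N_j}\|f\|,\qquad f\in\mathcal P_k.\tag{6}$$
They imply $\mathcal G_r\subset C^\infty(\bar B)$, and that derivatives map $\mathcal G_{r'}$ boundedly to $\mathcal G_r$ for $r<r'$.

The Legendre operator $-\operatorname{div}((I-y\otimes y)\nabla)$ is symmetric and preserves each $\mathcal P_k$. Looking at leading terms shows that it equals $k(k+n)$ on $V_k$. Therefore
$$\int_B\rho|\nabla f|^2+\sum_{i<j}\|\Omega_{ij}f\|^2=\sum_kk(k+n)\|f_k\|^2 .$$
Each $\Omega_{ij}$ is skew and preserves $V_k$. For any vector field $b$,
$$b\cdot\nabla=\rho\,b\cdot\nabla+(b\cdot y)\,y\cdot\nabla+\sum_{i<j}(y_ib_j-y_jb_i)\Omega_{ij}.$$
If $b$ is tangent to $\partial B$, then $|b\cdot y|\lesssim\rho\|b\|_{C^1}$. Hence
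$$\|b\cdot\nabla f\|\lesssim\|b\|_{C^1}\|\Lambda f\|\qquad(b\text{ tangent to }\partial B).\tag{7}$$

For pressures we use the spaces $Q_k=\{q\in\rho\mathcal P_{k-1}:q\perp\mathcal P_{k-2}\}$. We have $\rho\mathcal P_{L-1}=\bigoplus_{k\le L}Q_k$, and the union of these spaces is dense in $H^1_0(B)$. Integration by parts gives $\partial_jQ_k\subset V_k$. For a pressure $q$, the symbol $q_k$ denotes its $Q_k$ component, so that $\nabla q_k=P_k\nabla q$.

Let $\Pi_0$ be the average over vertical chords of $B$, which is the orthogonal projection onto functions of $y'$. Let $\Pi=1-\Pi_0$. Define the multipliers
$$\nu=\frac{\Lambda}{1+\delta\Lambda},\qquad \kappa=\Lambda^\gamma+\nu .$$

**Lemma 4.** *The projection $\Pi$ commutes with $P_k$, and $\partial_n:Q_k\to\Pi V_k$ is bijective. For $q\in Q_k$, uniformly in $\delta\in[0,1]$,*
$$\|\nabla q\|\lesssim\langle k\rangle\|\partial_nq\|,\qquad \|\nabla q\|\lesssim\nu(k)\|\nabla_\delta q\|.\tag{8}$$

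*Proof.* Given $f\in\mathcal P_k$, divide $\int_0^{y_n}f$ by $\rho$ as a polynomial in $y_n$, and differentiate. This gives $f=\partial_n(\rho g)+h(y')$ with $g\in\mathcal P_{k-1}$ and $h\in\mathcal P_k$. Then $\Pi_0f=h$. So the self-adjoint operator $\Pi_0$ preserves every $\mathcal P_k$, and hence commutes with $P_k$. Also $\partial_n:\rho\mathcal P_{k-1}\to\Pi\mathcal P_k$ is bijective, which gives the second claim.

Let $j<n$ and $\Omega=\Omega_{jn}$. Since $q$ vanishes on $\partial B$,
$$\langle\partial_n\Omega q,\partial_jq\rangle=\langle\partial_j\Omega q,\partial_nq\rangle.$$
Insert $\partial_n\Omega=\Omega\partial_n-\partial_j$ and $\partial_j\Omega=\Omega\partial_j+\partial_n$, and use that $\Omega$ is skew. The result is
$$\|\partial_jq\|^2+\|\partial_nq\|^2=2\langle\Omega\partial_nq,\partial_jq\rangle .$$
Thus $\|\partial_jq\|\le2\|\Omega\partial_nq\|\lesssim\langle k\rangle\|\partial_nq\|$. Together with $\delta\|\nabla q\|\le\|\nabla_\delta q\|$, this proves (8). ∎

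For a polynomial $f$, define $\mathcal Kf\in\bigoplus_l\nabla_\delta Q_l$ by
$$\langle\mathcal Kf,\nabla_\delta q\rangle=\langle f,q\rangle\quad\text{for all }q\in\textstyle\bigoplus_l Q_l.$$

**Lemma 5.** *Let all entries below be polynomials, with $q=0$ on $\partial B$. Then:*

- *(i) if $q\in Q_k$, then $\|\{q,f_2,\dots,f_n\}\|\lesssim\|\nabla_\delta q\|\prod_j\|\nabla^\delta f_j\|_\infty$;*
- *(ii) if $f\in V_k$, then $\|\{q,f,f_3,\dots,f_n\}\|\lesssim\|\Lambda f\|\,\|\nabla q\|_{C^1}\prod_j\|\nabla f_j\|_{C^1}$;*
- *(iii) if $f\in V_k$, then $\|\mathcal K\{f,f_2,\dots,f_n\}\|\lesssim\|f\|\prod_j\|\nabla^\delta f_j\|_\infty$;*
- *(iv) if $f\in V_k$ and $f_j\in\mathcal P_k$, then $\|\mathcal K\{f,f_2,\dots,f_n\}\|\lesssim\|\nu f\|\prod_j\|\nabla f_j\|_\infty$.*

*In each case the output lies in $\bigoplus_{|l-k|\le d}V_l$, where $d$ is the sum of the degrees of the gradients of the other entries.*

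*Proof.* Estimate (i) follows from $\{q,f_2,\dots,f_n\}=\det(\nabla_\delta q,\nabla^\delta f_2,\dots,\nabla^\delta f_n)$. In (ii) the bracket is $b\cdot\nabla f$, where $b$ is divergence-free. The field $b$ is tangent to $\partial B$ because $\nabla q$ is normal there, so (7) applies.

A symmetric or skew operator that raises degrees by at most $d$ maps $V_k$ into $\bigoplus_{|l-k|\le d}V_l$. This applies to multiplication by a polynomial and to $b\cdot\nabla$, and gives the localization in (i) and (ii).

For (iii) and (iv), use
$$\int_Bq\,\{f,f_2,\dots,f_n\}=-\int_Bf\,\{q,f_2,\dots,f_n\}.\tag{9}$$
By the localization in (i), only the $q_l$ with $|l-k|\le d$ contribute. Now (iii) follows from the determinant formula above. Estimate (iv) follows from (8), because $\nu(l)\lesssim\nu(k)$ for $l\le nk$. ∎

## 4. Moving labels

Let $w(s,y)$ be divergence-free and tangent to $\partial B$, and let $\chi(s)$ be its flow, with $\chi(1)=\mathrm{id}$. Suppose that $\pi|_{\partial B}=0$ and
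$$\begin{gathered}(\partial_s+w\cdot\nabla)\Phi=U,\qquad(\partial_s+w\cdot\nabla)U=a,\qquad a=-\operatorname{cof}(\nabla\Phi)\nabla(\tfrac12\hat\lambda\rho+\pi),\\ \operatorname{cof}(\nabla\Phi):\nabla a+{\det}''(\nabla\Phi)[\nabla U,\nabla U]=\delta_{ss}.\end{gathered}\tag{10}$$
Brackets commute with volume-preserving changes of variable. So $Y=\Phi\circ\chi$ and $q=(\frac12\hat\lambda\rho+\pi)\circ\chi$ satisfy the first equation of (2), and $(\det\nabla Y)_{ss}=\delta_{ss}$. For compatible data they therefore solve (2).

The affine motion corresponds to $(\Phi,U,a,w,\pi)=(Ty,T_1y,T_2y,w^0,0)$. Write
$$\Phi=Ty+\xi,\qquad U=T_1y+u,\qquad a=T_2y+\alpha,\qquad w=w^0+v,$$
and set $\mathcal C(\xi)=\operatorname{cof}(T+\nabla\xi)-\operatorname{cof}T$. Then (10) becomes
$$\xi_s+w\cdot\nabla\xi+Tv=u,\qquad u_s+w\cdot\nabla u+T_1v=\alpha,\tag{11}$$
$$\alpha+F^{-\top}\nabla_\delta\pi=-\mathcal C(\xi)\nabla\pi+\hat\lambda\,\mathcal C(\xi)y,\tag{12}$$
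$$\operatorname{cof}T:\nabla\alpha=-\mathcal C(\xi):\nabla\alpha-\mathcal N.\tag{13}$$
Here
$$\mathcal N=\mathcal C(\xi):T_2+{\det}''(T+\nabla\xi)[T_1+\nabla u,T_1+\nabla u]-{\det}''(T)[T_1,T_1].$$
This is a combination, with bounded coefficients, of brackets of components of $\xi$, $u$ and $y$. Each bracket has at least one entry from $\xi$ or $u$.

We now choose $v$. Its horizontal part will satisfy $\Pi v'=v'$. By Lemma 4, $v'_k=\partial_n\psi_k$ with $\psi_k\in Q_k^{n-1}$. Set $v_k^n=-\operatorname{div}'\psi_k$. Then $v_k\in V_k^n$ is divergence-free. It is tangent to $\partial B$, since $y\cdot v_k=\sum_j\Omega_{jn}\psi_k^j$. With
$$z=(1+\delta\Lambda)v',$$
the inequalities (8) give
$$\|v_k\|\lesssim\nu(k)\|z_k\|,\qquad \|v'_k\|+\delta\|v^n_k\|+\|Tv_k\|\lesssim\|z_k\|.\tag{14}$$
We determine $v'$, together with an auxiliary unknown $G=\Pi G$, by
$$T'(1+\delta^2\Lambda^2)v'+\Pi(w\cdot\nabla\xi')=\Pi u'-\delta_sG,\tag{15}$$
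$$G_s=\delta\,T'\Lambda^2v',\qquad G(1)=\Pi\xi'(1).\tag{16}$$
Apply $\Pi$ to the horizontal part of the first equation of (11), noting that $(Tv)'=T'v'$. By (15) and (16), $(\Pi\xi')_s=(\delta G)_s$. Hence
$$\Pi\xi'=\delta G.\tag{17}$$
This is the purpose of the choice (15): if $G$ is bounded, then $\xi'$ varies only by $O(\delta)$ along vertical chords.

The initial values are $\xi(1)=X_0-A(0)y$ and $u(1)=\xi(1)-(X_1-\dot A(0)y)$. We shall estimate
$$Z=(\kappa\xi,\ u,\ \Lambda^{-1/2}G).$$

## 5. Weighted estimates

Let $K\ge1$ be a constant, to be fixed in §6. Choose $\tau>r$ so large that
$$\gamma(\tau+3)+3K\le\tau-1.\tag{18}$$
Constants written $C_A$ depend only on $A$ and $n$, and **not** on $K$ or $\tau$. Other constants may depend on $K$ and $\tau$. No constant depends on $s$.

A weight $m=m(\Lambda)>0$ is *admissible* if, for real $\Lambda\geq1$,
$$-3/\Lambda\le\partial_\Lambda\log m\le(\tau-1)\Lambda^{\gamma-1}+3/\Lambda .$$
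Write $m_k$ for its value on $V_k$. If $k_j\le k$ for each $j$ and $|l-k|\le\sum k_j$, then $k_j\langle k\rangle^{\gamma-1}\le\langle k_j\rangle^\gamma$ gives
$$m_l\lesssim m_k\prod_j\langle k_j\rangle^3e^{(\tau-1)\langle k_j\rangle^\gamma}.\tag{19}$$

Our main weight is
$$M(s)=\exp\Big((\tau+3)\Lambda^\gamma+K\int_0^s\kappa(\sigma)\,d\sigma\Big).$$
Since $\int_0^1(1+\sigma^n\Lambda)^{-1}d\sigma\le2\Lambda^{-1/n}$, we have
$$\int_0^1\kappa\,d\sigma\le3\Lambda^\gamma,\qquad \int_0^1\partial_\Lambda\kappa\,d\sigma\le3\Lambda^{\gamma-1}.\tag{20}$$
The logarithmic $\Lambda$-derivatives of $\kappa$ and $1+\delta\Lambda$ lie in $[0,1/\Lambda]$. By (18) and (20), all the weights to which we apply the lemmas below are admissible. We also record
$$\Lambda\le\kappa^2,\qquad|\kappa_s|=\delta_s\nu^2\le n\kappa^2,\qquad\frac{\delta_s}{1+\delta\Lambda}\le\frac{n\delta^{1/2}}{1+\delta\Lambda}\le n\Lambda^{-1/2}.\tag{21}$$

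**Summation rule.** Expand each argument of a multilinear expression by degree. Consider the terms in which a given argument has the largest index $k$, the others having indices $k_j\le k$. Suppose each such term lies in $\bigoplus_{|l-k|\le\sum k_j}V_l$ and has norm at most $a(k)\prod_j\langle k_j\rangle^Nb_j(k_j)$. Then their sum $S$ satisfies
$$\|mS\|\lesssim\|ma\|_{\ell^2}\prod_j\|e^{\tau\Lambda^\gamma}b_j\|_{\ell^2}.\tag{22}$$
Indeed, for fixed $(k_j)$, at most $1+2\sum k_j$ values of $k$ contribute to each $V_l$. By (19), the sum over $k$ has weighted norm at most
$$C\|ma\|_{\ell^2}\prod_j\langle k_j\rangle^{N+4}e^{(\tau-1)\langle k_j\rangle^\gamma}b_j(k_j).$$
Summing over the $k_j$ by Cauchy–Schwarz gives (22). Applied to a product, (22) and (6) show that $\mathcal G_{\tau+1}$ is a Banach algebra, up to a constant in the norm.

Put $[f]=\|f\|_\tau+\delta^{-1}\|\Pi f\|_\tau$. We work under the assumption
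$$\mathfrak b:=[\xi]+\|\Lambda\xi\|_\tau+\|\Lambda u\|_\tau+\|G\|_\tau\le\eta,\tag{23}$$
where $\eta\le1$ is small, depending on $A$, $K$ and $\tau$. The functions in the next three lemmas are polynomials.

**Lemma 6.** *Under (23), for admissible $m$,*
$$\begin{aligned}
\|m\,\mathcal C(\xi)\nabla\pi\|&\lesssim\eta\|m\nabla_\delta\pi\|+\|\nabla_\delta\pi\|_\tau\|m\Lambda\xi\|,\\
\|m\,\mathcal K(\mathcal C(\xi):\nabla\alpha)\|&\lesssim\eta\|m\alpha\|+\|\alpha\|_\tau\|m\Lambda\xi\|,\\
\|m\,\mathcal C(\xi)y\|+\|m\,\mathcal K\mathcal N\|&\le(C_A+C\eta)(\|m\Lambda\xi\|+\|m\nu u\|),\\
\|m(v\cdot\nabla\xi)\|&\lesssim\eta\|mz\|+\|z\|_\tau\|m\Lambda\xi\|.
\end{aligned}$$

*Proof.* We apply (22), treating the entries $(Ty)^i$, $y_i$ and $\rho$ as fixed coefficients. Factors that do not carry the largest index are bounded by (5), (6), (8) and (14). In particular,
$$\|\nabla^\delta\xi_j\|_\infty\lesssim\langle j\rangle^N(\|\xi_j\|+\delta^{-1}\|\Pi\xi_j\|),\qquad\|\nabla\pi_j\|_{C^1}\lesssim\langle j\rangle^N\|\nabla_\delta\pi_j\|.$$

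The components of $\mathcal C(\xi)\nabla\pi$ are sums of brackets with one entry $\pi$, at least one entry from $\xi$, and the rest from $Ty$. Use Lemma 5(i) when $\pi$ has the largest index, and Lemma 5(ii) otherwise.

The expression $\mathcal C(\xi):\nabla\alpha$ has the same form with a component of $\alpha$ in place of $\pi$. Use Lemma 5(iii) when $\alpha$ has the largest index. Otherwise use Lemma 5(iv) and $\nu\le\Lambda$.

For the third line, use $y=-\frac12\nabla\rho$ and Lemma 5(ii), (iv). The terms linear in $(\xi,u)$ preserve each $V_k$, so their constant $C_A$ does not depend on the weight. All other terms carry a factor $\eta$.

For the last line, use the second bound in (14) when $v$ has the largest index. Otherwise use (7) and the skewness of $v_j\cdot\nabla$. ∎

The *truncated system* of order $L$ has unknowns $\xi,u,\alpha\in\mathcal P_L$, $\ G,v'\in\Pi\mathcal P_L$ and $\pi\in\rho\mathcal P_{L-1}$. We project (11), (12), (15), (16) and the data onto $\mathcal P_L$, and we test (13) against $\rho\mathcal P_{L-1}$.

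**Lemma 7.** *Under (23) with $\eta$ small, the truncated equations (12), (13), (15) determine $(\alpha,\pi,v)$ uniquely from $(\xi,u,G)$. If $m$ and $m/(1+\delta\Lambda)$ are admissible, then, uniformly in $L$,*
$$\|m\alpha\|+\|m\nabla_\delta\pi\|\le C_A(\|m\Lambda\xi\|+\|m\nu u\|),\qquad\|mz\|\le C_A\|mZ\|.\tag{24}$$

*Proof.* Let $f$ and $g$ be the right sides of (12) and (13). Testing (13) with $\pi_k$ and inserting (12) gives
$$\|F^{-\top}\nabla_\delta\pi_k\|^2=\langle f_k,F^{-\top}\nabla_\delta\pi_k\rangle+\langle P_k\mathcal Kg,\nabla_\delta\pi_k\rangle.$$
So $I_m:=\|m\alpha\|+\|m\nabla_\delta\pi\|\le C_A(\|mf\|+\|m\mathcal Kg\|)$. Let $I_*$ denote $I_m$ for $m=e^{\tau\Lambda^\gamma}$. Lemma 6 gives
$$I_m\le C\eta I_m+(C_A+C\eta+CI_*)(\|m\Lambda\xi\|+\|m\nu u\|).$$
Taking $m=e^{\tau\Lambda^\gamma}$ first, and using (23), we get $I_*\lesssim\eta$. The first bound in (24) follows.

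Divide (15) by $1+\delta\Lambda$, and use $(1+\delta\Lambda)^2\le2(1+\delta^2\Lambda^2)$. The operator $w^0\cdot\nabla$ preserves $V_k$ and has norm at most $C_A\langle k\rangle$ there. By (21) and the last line of Lemma 6, with weight $m/(1+\delta\Lambda)$,
$$\|mz\|\le C_A\|mZ\|+C\eta\|mz\|+C\|z\|_\tau\|m\nu\xi\|.$$
The same two steps give $\|z\|_\tau\lesssim\eta$ and then the second bound.

For fixed $(\xi,u,G)$ the equations are square linear systems in $(\alpha,\pi)$ and in $v'$. For the homogeneous systems, the estimates above read $I_*\le C\eta I_*$ and $\|z\|_\tau\le C\eta\|z\|_\tau$. So both systems are invertible. ∎

**Lemma 8.** *If $m$ is admissible and nondecreasing, then*
$$|\langle m(w\cdot\nabla f),mf\rangle|\lesssim\|z\|_\tau\|m\kappa^{1/2}f\|^2+\|m\kappa^{1/2}f\|\min\Big\{[f]\,\|m\kappa^{-1/2}z\|,\ \|f\|_\tau\|m\kappa^{1/2}z\|\Big\}.$$

*Proof.* The rotation $w^0$ contributes zero. Since $v_j\cdot\nabla$ is skew, the inner product equals
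$$\sum_j\sum_{k<l}(m_l^2-m_k^2)\langle v_j\cdot\nabla f_k,f_l\rangle .$$
By orthogonality, only terms with $l\le k+j$ and $j\le k+l$ occur.

If $j\le k$, admissibility gives
$$m_l^2-m_k^2=2m_km_l\sinh\log\frac{m_l}{m_k}\lesssim m_km_l\,\langle k\rangle^{\gamma-1}\langle j\rangle e^{(\tau-1)\langle j\rangle^\gamma}.$$
By (7), $\|v_j\cdot\nabla f_k\|\lesssim\langle j\rangle^N\|z_j\|\langle k\rangle\|f_k\|$. By Cauchy–Schwarz, these terms sum to at most $C\|z\|_\tau\|m\Lambda^{\gamma/2}f\|^2$.

If $j>k$, then $|l-j|\le k$ and $0\le m_l^2-m_k^2\le m_l^2$. By (14),
$$\|v_j\cdot\nabla f_k\|\lesssim\|z_j\|\min\{\|\nabla^\delta f_k\|_\infty,\ \kappa(j)\|\nabla f_k\|_\infty\}.$$
Write $m_l^2=(m\kappa^{1/2})_l(m\kappa^{-1/2})_l$, and use (19) to move the second factor from $l$ to $j$. Summing as in (22) gives the remaining term. ∎

## 6. Proof of Theorem 1

**Step 1: the energy estimate.** By Lemma 7, the truncated system is a smooth ordinary differential equation for $(\xi,u,G)$ while $s>0$ and (23) holds. Put $D=\|M\kappa^{1/2}Z\|$. In $\frac12\partial_s\|MZ\|^2$, the derivative of $M$ contributes $KD^2$. The other contributions are bounded as follows.

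- The terms $\kappa_s\xi$, $\kappa u$ and $\kappa Tv$ in $(\kappa\xi)_s$ contribute at most $C_AD^2$. This follows from (21), (14), and (24) with $m=M\kappa^{1/2}$.
- The terms $\alpha$ and $T_1v$ in $u_s$ contribute at most $C_AD^2$. Indeed, (24), (14) and $\Lambda\le\kappa^2$ give $\|M\kappa^{-1/2}\alpha\|+\|M\kappa^{-1/2}v\|\le C_AD$.
- Equation (16) gives $\|\Lambda^{-1/2}\partial_sG_k\|\le C_A\kappa(k)\|z_k\|$, which contributes at most $C_AD^2$.
- The transport terms contribute at most $C\eta D^2$ by Lemma 8. For $\xi$, take $m=M\kappa$ and the first entry of the minimum. For $u$, take $m=M$ and the second.

Therefore
$$\tfrac12\partial_s\|MZ\|^2\ge(K-C_A-C\eta)D^2.$$
Fix the constants in this order: $K=C_A+1$, then $\tau$ by (18), then $\eta$ small, then $R=\tau+4+3K$. We obtain $\|MZ\|(s)\le\|MZ\|(1)\lesssim\varepsilon$ for $s\le 1$, as long as (23) holds. With (24), (8) and (14), this gives
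$$\|(\xi,u,G,\alpha,\nabla\pi,v,z)\|_{\tau+2}+\|(\xi_s,u_s,G_s)\|_{\tau+1}\lesssim\varepsilon.\tag{25}$$
The term $\delta^{-1}\|\Pi\xi^n\|_\tau$ in $\mathfrak b$ is not yet controlled. We recover it from incompressibility, after removing the truncation.

**Step 2: removing the truncation.** For small $\varepsilon_0$ we have $\mathfrak b(1)<\eta$. Let $(s_L,1]$ be the maximal subinterval of $(0,1]$ on which the truncated solution exists with $\mathfrak b<\eta$. By (25), $(\xi,u,G)$ extends continuously to $s_L$. If $s_L>0$, then $\mathfrak b(s_L)=\eta$. Extend $(\xi,u,G)$ as a constant for $s<s_L$.

The embedding $\mathcal G_{\tau+2}\subset\mathcal G_{\tau+1}$ is compact. So, along a subsequence, $s_L\to s_*$ and $(\xi,u,G)$ converges in $C([0,1];\mathcal G_{\tau+1})$.

For each $s>s_*$, every limit point of $(\alpha,\nabla\pi,v)$ solves (12), (13), (15). Such a solution is unique, because the homogeneous estimates in Lemma 7 extend by density to $\mathcal G_{\tau+1}$. Hence $(\alpha,\nabla\pi,v)$ converges. By the same compactness and uniqueness, its limit is continuous in $s$. Passing to the limit in the time-integrated equations, we obtain a solution of (11)–(16) on $(s_*,1]$ satisfying (25).

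**Step 3: $s_*=0$.** By §4 and continuity, the limit satisfies (17) and $\det(T+\nabla\xi)=\delta$ for all $s>0$ in $[s_*,1]$. The latter identity says
$$\det(F+\nabla^\delta\xi)=1=\det F.$$
By (17) and (25), every entry of $\nabla^\delta\xi$ is $O(\varepsilon)$ in the algebra $\mathcal G_{\tau+1}$, except possibly $g=\delta^{-1}\partial_n\xi^n$. The determinant is affine in this entry, so
$$g\,\det(T'+\nabla'\xi')=O(\varepsilon)\quad\text{in }\mathcal G_{\tau+1}.$$
The second factor is invertible by a Neumann series. Hence $\|g\|_{\tau+1}\lesssim\varepsilon$.

Now $\delta^{-1}\Pi\xi^n=\Pi\int_0^{y_n}g$. The operator $\Pi\int_0^{y_n}$ is bounded on $L^2$ and raises degrees by at most one, so it maps $\mathcal G_{\tau+1}$ boundedly to $\mathcal G_\tau$. Thus $\mathfrak b\le C\varepsilon$, with $C$ independent of $s$ and $s_*$. If $s_*>0$, uniform convergence gives $\mathfrak b(s_*)=\eta$, a contradiction once $C\varepsilon_0<\eta$. So $s_*=0$, and §§2 and 4 give a global solution of (1).

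**Step 4: returning to particle labels.** We claim that, for a matrix $S$, a function $f\in\mathcal G_{\tau+1}$ and $s\in(0,1]$,
$$\|(Sy+f)\circ\chi(s)-SO(s)^\top y\|_\tau\lesssim\|f\|_{\tau+1}+\varepsilon|S|.\tag{26}$$
Note that $(\partial_\sigma+w^0\cdot\nabla)(O(\sigma)y)=0$. Hence the function on the left is $H(1)$, where
$$H_\sigma+w\cdot\nabla H=-SO(s)^\top O(\sigma)v\quad(s\le\sigma\le1),\qquad H(s)=f.$$
Take $m(\sigma)=\exp(\tau\Lambda^\gamma+\frac13\int_\sigma^1\kappa)$, which is at most $e^{(\tau+1)\Lambda^\gamma}$. For the Galerkin approximations of this transport equation, Lemma 8 and (25) give
$$\tfrac12\partial_\sigma\|mH\|^2\le-(\tfrac13-C\varepsilon)\|m\kappa^{1/2}H\|^2+C\varepsilon|S|\,\|mH\|.$$
Smooth solutions of the transport equation are unique, so (26) follows in the limit.

With $(S,f)=(T_2,\alpha)$, (26) gives $\|Y_{ss}-\hat A_{ss}y\|_\tau\lesssim\varepsilon$. That is,
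$$\|X_{tt}-\ddot Ay\|_\tau\lesssim\varepsilon(1+t)^{-3}.$$
Since $X_{tt}$ is continuous with values in $L^2$ and $r<\tau$, it is continuous with values in $\mathcal G_r$. Integrating twice gives (b).

With $(S,f)=(I,0)$, (26) gives $\|\chi-O^\top y\|_\tau\lesssim\varepsilon$. Since $p=s^{n+2}(\frac12\hat\lambda\rho+\pi)\circ\chi$, this proves (c).

The variable $(y',\delta y_n)$ ranges over a convex set. In this variable $\Phi$ has derivative $F+\nabla^\delta\xi=F+O(\varepsilon)$. So $\Phi$ is an embedding, which proves (a).

Finally, $X(t,\bar B)=s^{-1}\Phi(s,\bar B)$, and $\Phi=\Pi_0\Phi+O(\delta)$ uniformly. The map $\Pi_0\Phi=T(y',0)+\Pi_0\xi$ is $O(\varepsilon)$-close in every $C^j$ to a linear embedding of the unit $(n-1)$-disc. By (25) it is Lipschitz in $s\in[0,1]$. Its image $\Sigma$ satisfies (d).

**Step 5: uniqueness.** Let $(X,p)$ and $(\tilde X,\tilde p)$ be solutions with the same data and with $X,\tilde X\in C^2([0,t_1];\mathcal G_{r'})$. Put $\zeta=X-\tilde X$ and $\pi=p-\tilde p$. Then
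$$\zeta_{tt}+\operatorname{cof}(\nabla X)\nabla\pi=f,$$
where the components of $f$ are sums of brackets containing both $\tilde p$ and a component of $\zeta$. By (7), $\|f\|\lesssim\|\Lambda\zeta\|$.

Differentiate the two determinant constraints twice in time, subtract, and test with $\pi$. By (9),
$$|\langle\zeta_{tt},\operatorname{cof}(\nabla X)\nabla\pi\rangle|\lesssim\|\nabla\pi\|(\|\zeta\|+\|\zeta_t\|).$$
Hence $\|\nabla\pi\|+\|\zeta_{tt}\|\lesssim\|\Lambda\zeta\|+\|\zeta_t\|$. Since $\gamma\ge\frac12$, for every $N\geq 1$ we have $\|\Lambda\zeta\|\le N\|\zeta\|+Ce^{-r'\sqrt N/2}$. Gronwall's inequality gives
$$\sqrt N\|\zeta\|+\|\zeta_t\|\lesssim e^{(Ct-r'/2)\sqrt N}.$$
Letting $N\to\infty$ gives $\zeta=0$ for $t<r'/(2C)$. Repeating the argument covers $[0,t_1]$. ∎

## 7. Proof of Theorem 2

A thin sheet with shear across its thickness is unstable to bending. We show that a mode of degree $k$ grows at a rate comparable to $k$ while $\delta k$ is small, and hence for a time comparable to $k^{-1/n}$.

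**Step 1: reduction.** The linearization of (2), for $\xi=s\zeta$, is
$$\xi_{ss}+\operatorname{cof}(\hat A)\nabla\pi=\hat\lambda\,\mathcal T\xi,\qquad\operatorname{cof}\hat A:\nabla\xi=0,\qquad\pi|_{\partial B}=0,\tag{27}$$
where $\mathcal T\xi=\operatorname{cof}'(\hat A)[\nabla\xi]\,y$. The operator $\mathcal T$ is a matrix combination of the $\Omega_{ij}$. It is symmetric, because
$$\langle\mathcal T\xi,\tilde\xi\rangle=\tfrac12\int_B\rho\,{\det}''(\hat A)[\nabla\xi,\nabla\tilde\xi].$$
System (27) decouples over the spaces $V_k$. Fix a large $k$, and write $\xi(s,Oy)=Fx(s,y)$ with $x\in V_k^n$. By (5), the constraint is $x\perp\nabla_\delta Q_k$.

For $j<n$, define $R_j$ on $V_k$ by $R_jf=\partial_j\psi$, where $\psi\in Q_k$ and $\partial_n\psi=\Pi f$. By (8), $\|R_j\|\lesssim k$. The constraint says exactly that
$$x=E(x',h):=\Big(x',\ h-\delta\sum_{j<n}R_j^*x^j\Big),\qquad h\in\Pi_0V_k.$$
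So (27) is equivalent to the ordinary differential equation
$$E^*F^\top\big[(\partial_s+w^0\cdot\nabla)^2-\hat\lambda\tilde{\mathcal T}\big]FE\,\mathbf x=0,\qquad\mathbf x=(x',h),\tag{28}$$
where $\tilde{\mathcal T}$ is $\mathcal T$ with $T$ in place of $\hat A$.

Since $\hat Ae=O(s^n)$, we have $\hat A_se=-\hat Ae_s$ at $s=0$. By (4), shear implies $b:=|e_s(0)|>0$. After a fixed rotation of $y'$ we may assume $w^0(0)\cdot\nabla=\pm b\,\Omega_{1n}$. Put $S=-k^{-1}w^0(0)\cdot\nabla$, a uniformly bounded skew operator on $V_k$.

**Step 2: a second grading.** Slice $B$ into discs parallel to the $(y_1,y_n)$ plane. Let $W_j$ consist of the functions that are, on each disc, orthogonal polynomials of degree $j$. Let $J$ equal $j$ on $W_j$. For $n=2$, simply $W_j=V_j$.

The squared radius of the discs is $d^2=1-y_2^2-\dots-y_{n-1}^2$. By scaling and parity, projecting a monomial onto $W_j$ produces only even powers of $d$ and does not raise its total degree. So $J$ preserves $V_k$, and $0\le J\le k$ there. It commutes with $\Pi_0$, $\Omega_{1n}$ and $R_1$, by §3 applied on each disc.

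Every $\Omega_{il}$ and $R_i$ maps $W_j\cap V_k$ into $W_{j-1}\oplus W_j\oplus W_{j+1}$. For $\Omega_{il}$, this holds because it is skew and raises the degree in $(y_1,y_n)$ by at most one. For $R_i$, the function $\psi$ has degree at most $j+1$ in $(y_1,y_n)$, and on each disc it is orthogonal to degrees at most $j-2$. Integration by parts gives the same for $\partial_i\psi$.

If $h$ is independent of $y_n$, then $\Pi_0\Omega_{1n}h=0$ and
$$\Pi_0\Omega_{1n}^2h=\tfrac13\big[(d^2-y_1^2)\partial_1^2-3y_1\partial_1\big]h=-\tfrac13J(J+2)h.$$
The last equality is the Legendre eigenvalue formula on each disc. The space $\Pi_0V_k\cap W_k$ is nonzero: it contains $d^kU_k(y_1/d)$, where $U_k$ is the Chebyshev polynomial of the second kind.

**Step 3: growth near $s=0$.** Let $\theta>0$ be small. Set $s_k=(\theta/k)^{1/n}$ and $\sigma=k(s_k-s)$, and consider $s\in[s_k/2,s_k]$. On this interval $E$ differs from the inclusion by $O(\theta)$. As $k\to\infty$, we have $F=F(0)+o(1)$ and $-k^{-1}w^0\cdot\nabla=S+o(1)$. The first two $\sigma$-derivatives of these three operators are $o(1)$, and so is $k^{-2}\tilde{\mathcal T}$. The matrix $F(0)$ is block diagonal. For large $k$, equation (28) therefore becomes
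$$\big((\partial_\sigma+S)^2x',\ h_{\sigma\sigma}-\mu^2h\big)=\mathcal B_2\mathbf x_{\sigma\sigma}+\mathcal B_1\mathbf x_\sigma+\mathcal B_0\mathbf x,\qquad\mu=\frac bk\sqrt{\frac{J(J+2)}3}.\tag{29}$$
Here $\|\mathcal B_i\|\le C\theta$, and each $\mathcal B_i$ changes $J$ by at most $4$. Hence the $\mathcal B_i$ are also $O(\theta)$ in the norm $\|e^{k-J}\cdot\|$. We can solve for $\mathbf x_{\sigma\sigma}$ in both norms. So $\mathbf u=(\mathbf x,\mathbf x_\sigma)$ solves a first-order system whose generator is bounded in both norms, uniformly in $k$.

Put $\mu_0=b/4$ and $\tilde\mu=\max(\mu,\mu_0)$, so that $\tilde\mu=\mu$ where $J\ge k/2$. At $\sigma=0$, take
$$x'=x'_\sigma=0,\qquad 0\ne h\in\Pi_0V_k\cap W_k,\qquad h_\sigma=\tilde\mu h.$$
Since $\sigma\le k^\gamma$, the weighted bound gives, for large $k$,
$$\|1_{J<k/2}\,\mathbf u(\sigma)\|\le e^{C\sigma-k/2}\|\mathbf u(0)\|\le\theta\|\mathbf u(0)\|.$$
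So (29) holds with $\tilde\mu$ in place of $\mu$ and a right side of norm at most $C\theta(\|\mathbf u\|+\|\mathbf u(0)\|)$. Define
$$N_+=\|h_\sigma+\tilde\mu h\|,\qquad N_-^2=\|h_\sigma-\tilde\mu h\|^2+\|(\partial_\sigma+S)x'\|^2+\mu_0^2\|x'\|^2.$$
Then $N_++N_-$ is comparable to $\|\mathbf u\|$, and $N_-(0)=0$. Since $S$ is skew,
$$N_+'\ge\mu_0N_+-\mathcal R,\qquad N_-'\le\tfrac12\mu_0N_-+\mathcal R,\qquad\mathcal R=C\theta\,(N_++N_-+N_+(0)).$$
Fix $\theta$ with $3C\theta<\mu_0/4$. Then the inequalities $N_-\le N_+$ and $N_+\ge N_+(0)$ persist, and $N_+'\ge\frac34\mu_0N_+$. The $\sigma$-interval has length $\frac12\theta^{1/n}k^\gamma$. The norms of $\mathbf u$ and of $\Xi=(\xi,\xi_s)$ are comparable up to a power of $k$. So (27) has a nonzero solution in $V_k^n$ with
$$\|\Xi(s_k/2)\|\ge e^{c_1k^\gamma}\|\Xi(s_k)\|,\tag{30}$$
where $c_1>0$ is independent of $k$.

**Step 4: growth from the initial time.** Let $\Gamma$ be the supremum of $\|\Xi(s)\|/\|\Xi(1)\|$ over nonzero solutions in $V_k^n$ and $s\in[s_k/2,1]$. Since $\mathcal T$ is symmetric, the Wronskian $\langle\xi_s,\tilde\xi\rangle-\langle\xi,\tilde\xi_s\rangle$ of two solutions is constant.

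Let $\mathbb P$ be the orthogonal projection onto the constraint space at $s=1$. Solutions are parametrized by $\xi(1)$ and $\mathbb P\xi_s(1)$. Differentiating $\langle\xi,\operatorname{cof}(\hat A)\nabla q\rangle=0$ gives $\|(1-\mathbb P)\xi_s(1)\|\lesssim\|\xi(1)\|$.

For the solution in (30), choose $\tilde\xi(1)=\mathbb P\xi_s(1)$ and $\mathbb P\tilde\xi_s(1)=-\xi(1)$. Evaluating the Wronskian at $s=1$ and at $s=s_k$ gives
$$\|\Xi(1)\|^2\lesssim\|\Xi(s_k)\|\,\Gamma\,\|\Xi(1)\|.$$
Hence $\|\Xi(s_k/2)\|\le\Gamma\|\Xi(1)\|\lesssim\Gamma^2\|\Xi(s_k)\|$, and $\Gamma\gtrsim e^{c_1k^\gamma/2}$.

Since $\xi=s\zeta$ and $s\xi_s=\xi-\zeta_t$, every solution satisfies
$$\|\Xi(s)\|\lesssim k\Big(\|\zeta(0)\|+\sup_t\|\zeta_t\|\Big)\qquad(s\ge s_k/2).$$
This proves the linear statement, with $c=c_1/5$.

**Step 5: the nonlinear statement.** Let $\zeta$ be the solution just found. Put $g=A(0)^{-1}\zeta(0)$ and $f=\zeta_t(0)-\dot A(0)g$. The linearized constraint and its time derivative say that $\operatorname{div}g=0$ and $\operatorname{cof}A(0):\nabla f=0$.

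Let $\phi_\epsilon$ be the time-$\epsilon$ flow of the polynomial field $g$. The data
$$X_0^\epsilon=A(0)\phi_\epsilon,\qquad X_1^\epsilon=(\dot A(0)y+\epsilon f)\circ\phi_\epsilon$$
are compatible. They differ from the affine data by $\epsilon(\zeta(0),\zeta_t(0))+O(\epsilon^2)$ on a complex neighbourhood of $\bar B$, and hence in every $\mathcal G_R$.

By Theorem 1(b) and (c), a subsequence of $(X^\epsilon-Ay)/\epsilon$ converges in $C^1_{\rm loc}([0,\infty);C^\infty(\bar B))$. The second time derivatives and the quotients $(p^\epsilon-p_A)/\epsilon$ converge weakly. The limit solves the linearized equations with the data of $\zeta$. Each of its components in $V_l^n$ solves a linear ordinary differential equation, so the limit is $\zeta$.

As $\epsilon\to0$ along this subsequence, the ratio in Theorem 2 therefore has lower limit at least $e^{2ck^\gamma-c\langle k\rangle^\gamma}$. This tends to infinity with $k$. ∎

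## References

[A] V. K. Andreev, Vortex perturbations of the nonstationary motion of a liquid with a free boundary, *J. Appl. Mech. Tech. Phys.* 16 (1975), 713–723.

[AD] T. Alazard, J.-M. Delort, Global solutions and asymptotic behavior for two dimensional gravity water waves, *Ann. Sci. Éc. Norm. Supér.* 48 (2015).

[BM] J. Bedrossian, N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, *Publ. Math. IHÉS* 122 (2015).

[BR] G. Backus, M. Rieutord, Completeness of inertial modes of an incompressible non-viscous fluid in a corotating ellipsoid, arXiv:1606.02114.

[CS] D. Coutand, S. Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, *J. Amer. Math. Soc.* 20 (2007).

[CV] Y. Colin de Verdière, J. Vidal, The spectrum of the Poincaré operator in an ellipsoid, arXiv:2305.01369.

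[E] D. Ebin, The equations of motion of a perfect fluid with free boundary are not well posed, *Comm. Partial Differential Equations* 12 (1987).

[GMS] P. Germain, N. Masmoudi, J. Shatah, Global solutions for the gravity water waves equation in dimension 3, *Ann. of Math.* 175 (2012).

[GP] D. Ginsberg, F. Pusateri, Long time regularity for 3d gravity waves with vorticity, arXiv:2401.10096.

[HJ] M. Hadžić, J. Jang, Expanding large global solutions of the equations of compressible fluid mechanics, *Invent. Math.* 214 (2018).

[IP] A. Ionescu, F. Pusateri, Global solutions for the gravity water waves system in 2d, *Invent. Math.* 199 (2015).

[L] H. Lindblad, Well-posedness for the motion of an incompressible liquid with free surface boundary, *Ann. of Math.* 162 (2005).

[LO] C. D. Levermore, M. Oliver, Analyticity of solutions for a generalized Euler equation, *J. Differential Equations* 133 (1997).

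[P] V. V. Pukhnachev, Small perturbations of plane unsteady motion of an ideal incompressible fluid with a free boundary in the shape of an ellipse, *J. Appl. Mech. Tech. Phys.* 12 (1971), 530–538.

[RSS] J. Roberts, S. Shkoller, T. C. Sideris, Affine motion of 2d incompressible fluids surrounded by vacuum and flows in SL(2,ℝ), arXiv:1811.07781.

[RSW] A. Rosevear, S. Sottile, W. W. Y. Wong, Geodesic motion on SL(n) with the Hilbert–Schmidt metric, arXiv:2101.09266.

[S] T. C. Sideris, Global existence and asymptotic behavior of affine motion of 3D ideal fluids surrounded by vacuum, *Arch. Ration. Mech. Anal.* 225 (2017).

[Se] D. Serre, Solutions classiques globales des équations d'Euler pour un fluide parfait compressible, *Ann. Inst. Fourier* 47 (1997).

[SS] S. Shkoller, T. C. Sideris, Global existence of near-affine solutions to the compressible Euler equations, *Arch. Ration. Mech. Anal.* 234 (2019).

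[V] Global regularity for 2D gravity water waves with two retreating point vortices, preprint, arXiv:2609.01250.

[W] S. Wu, Global wellposedness of the 3-D full water wave problem, *Invent. Math.* 184 (2011).
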